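\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Finite-Dimensional Dynamics in Hard-Sphere Gases]{Finite-Dimensional Dynamics and Stability of Steady States in Boundary-Driven Hard-Sphere Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}


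\begin{abstract}
The long-time dynamics of the hard-sphere Boltzmann equation in a bounded three-dimensional domain with inflow or diffusely reflecting walls is shown to be finite-dimensional under the usual hydrodynamic bounds on the densities of mass, energy, and entropy. Neither the solutions nor the boundary data need to be close to a Maxwellian. Solutions obeying these bounds approach a compact attractor whose fractal dimension is at most a constant times the volume of the domain divided by the cube of the mean free path, and a comparable number of cell averages determines them asymptotically. Moreover, the principle of linearized stability and instability is proved for steady states of arbitrary size, with no a priori assumption on the perturbed solutions. The proofs rest on an estimate for the linearized equation whose constants do not depend on the size of the domain.
\end{abstract}

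\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Consider a rarefied gas of hard spheres in a vessel $\Om\subset\R^3$ with outer unit normal $n$. Let $F=F(t,x,v)\ge 0$ be the density of particles with position $x\in\Om$ and velocity $v\in\R^3$ at time $t\ge0$. If $\ve>0$ denotes the Knudsen number, that is, the scaled mean free path, then $F$ obeys
\begin{subequations}\label{BE}
\begin{align}
\partial_tF+v\cdot\nabla_xF&=\ve^{-1}Q(F,F)\,, && x\in\Om\,,\quad v\in\R^3\,,\\
F&=G+\cB F\,, && x\in\partial\Om\,,\quad v\cdot n(x)<0\,.
\end{align}
\end{subequations}
Here, $G=G(x,v)$ is a prescribed inflow, while
$$
(\cB F)(t,x,v):=\int_{u\cdot n(x)>0}\mu(x,v,u)\,F(t,x,u)\,u\cdot n(x)\,\rd u
$$
accounts for the particles re-emitted by the wall. The collision operator is $Q(f,g):=Q^+(f,g)-\nu[f]\,g$, where
\begin{align*}
Q^+(f,g)(v)&:=\frac1{4\pi}\int_{\R^3}\int_{\mathbb{S}^2}|v-v_*|\,f(v_*')\,g(v')\,\rd\sigma\,\rd v_*\,,\\
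\nu[f](v)&:=\int_{\R^3}|v-u|\,f(u)\,\rd u\,,
\end{align*}
and $v',v_*'=(v+v_*)/2\pm|v-v_*|\sigma/2$.

In a closed vessel at rest with uniform wall temperature, the $H$-theorem drives the gas towards a Maxwellian. This mechanism has been studied for large solutions under various a priori bounds, mostly on the torus, see e.g. \cite{DV,GMM,HJKLP,Lee}. It is lost when the walls move, are heated unevenly, or inject gas. Weak driving still leads to a stable steady state near a Maxwellian, see \cite{EGKM} and the recent papers \cite{CZ,Medina}. Stronger driving produces bifurcations of Taylor--Couette type and, in the presence of gravity, of B\'enard type. These have been analyzed rigorously near equilibrium \cite{AEMN,AN} and numerically away from it \cite{Sone}. In general, one thus has no reason to expect convergence to a single state, and the question becomes how many degrees of freedom survive in the long run.

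For viscous incompressible fluids the answer is classical. Finitely many modes or volume averages determine a planar flow asymptotically \cite{FP,JT}, and bounded invariant sets have finite dimension \cite{Lad}. In three dimensions, where boundedness in a strong norm has to be assumed, this dimension is controlled by the number of cubes of the size of the dissipation length that fit into the domain \cite{CFT}. These results rely on parabolic smoothing. Problem~\eqref{BE} has no such smoothing: it transports discontinuities and even creates them at non-convex walls \cite{Kim}. To our knowledge it has remained open whether its dynamics far from equilibrium is finite-dimensional, and whether eigenvalues decide the stability of a steady state far from equilibrium. We answer both questions herein.

Since global bounds for large solutions of~\eqref{BE} are not known, the first question requires an a priori assumption, as it does for the three-dimensional Navier--Stokes equations. We use the \emph{hydrodynamic bounds}
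\begin{equation}\label{HB}
F\ge0\,,\qquad\int_{\R^3}F\,\rd v\ge\frac1M\,,\qquad \int_{\R^3}F\,\big(1+|v|^2+\log(1+F)\big)\,\rd v\le M
\end{equation}
for a.e. $(t,x)$, where $M$ is arbitrarily large. They exclude vacuum and bound the densities of mass, energy, and entropy. They are the standard hypothesis of the conditional regularity theory for collision kernels without cutoff \cite{IS}.

Before turning to the general statements we describe the outcome for diffuse reflection, that is, for
\begin{equation}\label{diffuse}
G=0\,,\qquad \mu(x,v,u)=\frac1{2\pi\Theta(x)^2}\exp\Big(-\frac{|v-U(x)|^2}{2\Theta(x)}\Big)
\end{equation}
with wall temperature $\Theta$ and tangential wall velocity $U$. We write $\jp v:=(1+|v|^2)^{1/2}$, fix $q>6$, and consider solutions in the space $Z$ of functions $F$ with $\jp v^qF\in L_\infty(\Om\times\R^3)$.

\begin{prop}\label{P:intro}
Let $\Om$ be a bounded domain of class $C^2$ and let $M\ge1$. Assume~\eqref{diffuse}, where $\Theta>0$, $1/\Theta$, and $U$ are bounded and measurable. There is $C>0$ such that the following hold for every $\ve\in(0,1]$:
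\begin{itemize}
\item[\bf (a)] There is a compact subset of $Z$ of fractal dimension at most $C\ve^{-3}$ that attracts, in the norm of $Z$, every global solution to~\eqref{BE} satisfying~\eqref{HB}.
\item[\bf (b)] There are at most $C\ve^{-3}$ cells in $\Om\times\R^3$ with the following property. If the integral of the difference of two such solutions over each cell tends to zero as $t\to\infty$, then this difference tends to zero in $Z$.
\end{itemize}
\end{prop}

Thus the gas has a bounded number of degrees of freedom per cubic mean free path. The change of variables $(t,x)\mapsto(\ve t,\ve x)$ reduces~\eqref{BE} to the case $\ve=1$ in the domain $\ve^{-1}\Om$. We therefore take $\ve=1$ until Section~\ref{Sec5} and keep all constants independent of the size of the domain.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main Results}\label{Sec2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection*{General Assumptions and Notation}

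Fix $q>6$, $r\in(0,1]$, and $M\ge1$, and put $w(v):=\jp v^{-q}$. For functions of $v$ alone, $\|\cdot\|_p$ is the norm of $L_p(\R^3)$ and $|g|_w:=\|g/w\|_\infty$. The norm of $Z$ is
$$
\|g\|:=\|g/w\|_{L_\infty(\Om\times\R^3)}\,.
$$
Let $\Om\subset\R^3$ be a nonempty bounded open set of class $C^2$ such that
\begin{subequations}\label{A}
\begin{equation}\label{A1}
B\big(x-rn(x),r\big)\subset\Om\,,\qquad B\big(x+rn(x),r\big)\cap\Om=\emptyset\,,\qquad x\in\partial\Om\,,
\end{equation}
and set $\Sigma_\pm:=\{(x,v)\in\partial\Om\times\R^3\,;\,\pm v\cdot n(x)>0\}$. The boundary data are measurable and satisfy
\begin{equation}\label{A2}
0\le G(x,v)\le Mw(v)\,,\qquad 0\le\mu(x,v,u)\le Mw(v)\,,
\end{equation}
and the wall re-emits at most what it receives:
\begin{equation}\label{A3}
\int_{v\cdot n(x)<0}\mu(x,v,u)\,|v\cdot n(x)|\,\rd v\le1\,.
\end{equation}
\end{subequations}

A \emph{solution} to~\eqref{BE} on a closed time interval is a measurable function $F$ such that $F/w$ is bounded on compact subintervals, the equation holds in the sense of distributions, and the boundary condition holds in the sense of traces. The same notion is used for the linear problems below. Then $F(t)\in Z$ is defined for every $t$, see Appendix~\ref{AppB}. No continuity in $(x,v)$ and no compatibility condition are required. A solution to~\eqref{BE} is \emph{admissible} if it satisfies~\eqref{HB}, and \emph{global} if it is defined on $[0,\infty)$.

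For $h\in\{2^{-j}\,;\,j\ge1\}$, an \emph{$h$-cube} is a cube of the grid of mesh size $h$ in $\R^3$ or in $\R\times\R^3$. We denote by $\cV_h$ the finite set of $h$-cubes contained in $[-1/h,1/h]^3$. For $g\in Z$, let $\sP_hg$ be the vector with components
$$
\int_{X\cap\Om}\int_Vg(x,v)\,\rd v\,\rd x\,,\qquad X\text{ an $h$-cube meeting }\Om\,,\quad V\in\cV_h\,,
$$
and let $|\sP_hg|$ be its maximum norm. Finally, if $\mathcal N(\cA,\delta)$ is the least number of sets of diameter at most $\delta$ that cover $\cA\subset Z$, then the fractal dimension of $\cA$ is
$$
\dim\cA:=\limsup_{\delta\to0}\frac{\log\mathcal N(\cA,\delta)}{\log(1/\delta)}\,.
$$

\subsection*{Pointwise Bounds}

The hydrodynamic bounds enter through the following auxiliary result. For $L\ge1$ we set
$$
\cF_L:=\big\{f:\R^3\to\R\,;\ 0\le f\le Lw\,,\ \nu[f]\ge\jp\cdot/L\big\}\,.
$$

\begin{prop}\label{P:bounds}
Suppose~\eqref{A}. There is $L=L(q,M)$ and, for every $B>0$, a time $t_B=t_B(q,M)$ such that each global admissible solution with $\|F(0)\|\le B$ satisfies $F(t,x,\cdot)\in\cF_L$ for $t\ge t_B$ and a.e. $x\in\Om$.
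\end{prop}

Bounds of this kind go back to Carleman \cite{Carleman} and Arkeryd \cite{Arkeryd} in the spatially homogeneous case. For inhomogeneous versions in other settings see \cite{GHS,IMS,Zhu}. A proof is included in Appendix~\ref{AppA}.

\subsection*{Finite-Dimensional Dynamics}

We introduce the invariant set
$$
\cA:=\Big\{F(0)\,;\ F\text{ is an admissible solution on $\R$ with }\sup_{t\in\R}\|F(t)\|<\infty\Big\}\,.
$$
It contains all admissible steady states and periodic orbits. Our main result reads as follows.

\begin{thm}\label{MainT}
Suppose~\eqref{A} and that a global admissible solution exists. There are $a,h,C>0$, depending only on $q$, $r$, and $M$, such that the following hold:
\begin{itemize}
\item[\bf (a)] The set $\cA$ is nonempty and compact in $Z$, and $\dist_Z(F(t),\cA)\to0$ as $t\to\infty$, uniformly for all global admissible solutions with $F(0)$ in a bounded subset of $Z$. Moreover,
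$$
\log\mathcal N(\cA,\delta)\le C\,|\Om|\,\log(2/\delta)\,,\qquad 0<\delta\le1\,.
$$
In particular, $\dim\cA\le C|\Om|$.
\item[\bf (b)] The vector $\sP_hg$ has at most $C|\Om|$ components. If $F_1,F_2$ are global admissible solutions with $\|F_i(0)\|\le B$, then $g:=F_1-F_2$ satisfies
\begin{equation}\label{det}
\|g(t)\|\le Ce^{-a(t-s)}\|g(s)\|+C\int_s^te^{-a(t-\sigma)}\,|\sP_hg(\sigma)|\,\rd\sigma\,,\qquad t\ge s\ge t_B\,.
\end{equation}
In particular, $\sP_hg(t)\to0$ as $t\to\infty$ implies $\|g(t)\|\to0$.
\end{itemize}
\end{thm}

Compactness and attraction hold in a weighted supremum norm, although the solutions are in general discontinuous. Note also that~\eqref{det} gives $\|F_1-F_2\|\le (C/a)\,|\sP_h(F_1-F_2)|$ for admissible steady states. These thus form a Lipschitz graph over a subset of a Euclidean space of dimension at most $C|\Om|$.

\subsection*{Linearized Stability and Instability}

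Let $F_*$ be an admissible steady state. Every nonnegative steady state in $Z$ whose mass density is bounded away from zero is admissible for $M$ large enough. We call the wall \emph{impermeable} if $G=0$ and equality holds in~\eqref{A3}. In this case the total mass is conserved, and we let $Z_0$ be the space of all $g\in Z$ with $\iint g\,\rd v\,\rd x=0$. Otherwise we put $Z_0:=Z$. An \emph{eigenvalue} is a number $\lambda\in\C$ for which
\begin{equation}\label{EV}
\lambda\varphi+v\cdot\nabla_x\varphi=Q(F_*,\varphi)+Q(\varphi,F_*)\ \text{ in }\Om\times\R^3\,,\qquad \varphi=\cB\varphi\ \text{ on }\Sigma_-\,,
\end{equation}
has a solution $\varphi\ne0$ in the complexification of $Z_0$.

\begin{thm}\label{T:stab}
Suppose~\eqref{A} and let $F_*$ be an admissible steady state.
\begin{itemize}
\item[\bf (a)] There are $a,C>0$, depending only on $q$, $r$, and $M$, such that at most $C|\Om|$ eigenvalues, counted with multiplicity, satisfy $\mathrm{Re}\,\lambda\ge-a/2$.
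\item[\bf (b)] If all eigenvalues have negative real part, then there are $\delta,\omega,C_*>0$ with the following property. Each $F_0\in F_*+Z_0$ with $F_0\ge0$ and $\|F_0-F_*\|\le\delta$ is the initial value of a unique nonnegative global solution, and
$$
\|F(t)-F_*\|\le C_*e^{-\omega t}\|F_0-F_*\|\,,\qquad t\ge0\,.
$$
\item[\bf (c)] If some eigenvalue has positive real part, then there is $\ve_0>0$ with the following property. For every $\delta>0$ there is a nonnegative solution on some interval $[0,T]$ with $F(0)\in F_*+Z_0$ and
$$
\|F(0)-F_*\|\le\delta\,,\qquad \|F(T)-F_*\|_{L_1(\Om\times\R^3)}\ge\ve_0\,.
$$
\end{itemize}
\end{thm}

In contrast to Theorem~\ref{MainT}, no bound is assumed here for the time-dependent solutions.

Both theorems follow from one estimate for the equation linearized at an arbitrary measurable function with values in $\cF_L$, see Theorem~\ref{T:lin}. Away from Maxwellians the linearized collision operator is neither symmetric nor dissipative. We use instead that the collision frequency dominates its nonlocal part at large velocities, as in \cite{GMM}. What remains of the nonlocal part essentially sees only finitely many velocity averages, by the smoothing of the gain term \cite{Lions}, and these averages are regular in $(t,x)$ \cite{GLPS}. We pass from integral to pointwise bounds by iterating Duhamel's formula in the manner of Vidav \cite{Vidav} and Guo \cite{Guo}. All steps are carried out in uniformly local norms, which is why the final bounds are linear in $|\Om|$.

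\subsection*{Paper Outline}

Section~\ref{Sec3} is devoted to the linear problem. Theorems~\ref{MainT} and~\ref{T:stab} are derived in Section~\ref{Sec4}. Section~\ref{Sec5} treats concrete boundary conditions and contains the proof of Proposition~\ref{P:intro}. Proposition~\ref{P:bounds} is proved in Appendix~\ref{AppA}, and Appendix~\ref{AppB} lists the standard facts on transport equations that we use.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Linear Problem}\label{Sec3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $L\ge1$ is arbitrary. Constants depend only on $q$, $r$, $M$, $L$, and on the parameters displayed as subscripts. Setting
$$
K_fg:=2Q^+(f,g)-f\,\nu[g]
$$
and using the symmetry of $Q^+$, we have $Q(f,g)+Q(g,f)=K_fg-\nu[f]g$. Given a measurable coefficient $F$ with $F(t,x,\cdot)\in\cF_L$ for a.e. $(t,x)$, we write $\nu:=\nu[F]$ and $K:=K_F$ and consider
\begin{equation}\label{LP}
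\begin{aligned}
\partial_tg+v\cdot\nabla_xg+\nu g&=Kg+H &&\text{in }(0,T)\times\Om\times\R^3\,,\\
g&=\cB g&&\text{on }(0,T)\times\Sigma_-\,.
\end{aligned}
\end{equation}
The source is measured by
$$
[H]:=\big\|H/(\jp vw)\big\|_{L_\infty((0,T)\times\Om\times\R^3)}\,.
$$

\subsection{Preliminaries}

Let $E(v,u)$ be the plane through $v$ orthogonal to $u-v$. Carleman's representation \cite{Carleman} reads
\begin{equation}\label{Carl}
\begin{split}
Q^+(f,g)(v)&=\frac1\pi\iint f(u)\,g(z)\,\delta_0\big((u-v)\cdot(z-v)\big)\,\rd u\,\rd z\\
&=\frac1\pi\int_{\R^3}\frac{f(u)}{|u-v|}\int_{E(v,u)}g(z)\,\rd S(z)\,\rd u\,,
\end{split}
\end{equation}
where $\delta_0$ is the Dirac measure. We define
\begin{align*}
I[f](v)&:=\int_{\R^3}\frac{|f(u)|}{|u-v|}\,\rd u\,,\\
\Gamma[f](v)&:=\frac2\pi\int_{\R^3}\frac{|f(u)|}{|u-v|}\int_{E(v,u)\cap\{|z|\ge|u|\}}w(z)\,\rd S(z)\,\rd u\,.
\end{align*}
Distinguishing in~\eqref{Carl} which of $|u|$ and $|z|$ is larger, we get
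\begin{equation}\label{split}
2|Q^+(f,g)|\le|g|_w\,\Gamma[f]+|f|_w\,\Gamma[g]\,.
\end{equation}
We also use the elementary bounds
\begin{equation}\label{elem}
I[f]\le C\,\|f\|_\infty^{1/3}\|f\|_1^{2/3}\,,\qquad \int_{E\cap\{\jp z\ge\varrho\}}w\,\rd S\le\frac{2\pi}{q-2}\,\varrho^{2-q}\,,
\end{equation}
the latter for every plane $E$ and every $\varrho>0$.

\begin{lem}\label{L:Gamma}
There are $\gamma_0\in(0,1)$ and $C>0$, depending only on $q$, such that
\begin{equation}\label{G1}
\Gamma[f]\le\Big(\gamma_0\,\nu[|f|]+C\,\|f\|_\infty^{1/3}\,\|\jp\cdot^2f\|_1^{2/3}\,\jp v^{2/3}\Big)w
\end{equation}
and
\begin{equation}\label{G2}
\jp v\,I[g]+\frac{\nu[|g|]}{\jp v}+\frac{\Gamma[g]}{\jp v\,w}\le C\,|g|_w^{2/3}\,\|g\|_1^{1/3}\,.
\end{equation}
In particular,
\begin{equation}\label{bil}
|Q^+(f,g)|+|\nu[f]\,g|\le C\,|f|_w\,|g|_w\,\jp v\,w\,.
\end{equation}
\end{lem}

\begin{proof}
For $z\in E(v,u)$ we have $|u|^2+|z|^2=|v|^2+|u+z-v|^2\ge|v|^2$. If $|z|\ge|u|$, then $\jp z^2\ge\jp v^2/2$, and~\eqref{elem} yields
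\begin{equation}\label{G3}
\Gamma[f]\le C\,\jp v^2\,w\,I[f]\,.
\end{equation}
Since $q>6$, we may fix $\theta\in(0,1)$ with
$$
\gamma_0:=\frac4{q-2}\,(1-\theta^2)^{1-q/2}\,(1-\theta)^{-2}<1\,.
$$
If $\jp u\le\theta\jp v$, then $\jp z^2\ge(1-\theta^2)\jp v^2$ on $E(v,u)$ and $|u-v|\ge(1-\theta)\jp v$. By~\eqref{elem}, these $u$ contribute at most $\gamma_0\,\nu[|f|]\,w$ to $\Gamma[f]$. The restriction of $f$ to $\{\jp u>\theta\jp v\}$ has $L_1$-norm at most $(\theta\jp v)^{-2}\|\jp\cdot^2f\|_1$. Applying~\eqref{G3} and~\eqref{elem} to it gives~\eqref{G1}.

Next, $\|\jp\cdot^2g\|_1\le C|g|_w$, so that
$$
\|\jp\cdot g\|_1\le C\,|g|_w^{1/2}\|g\|_1^{1/2}\le C\,|g|_w^{2/3}\|g\|_1^{1/3}\,.
$$
This bounds the second term in~\eqref{G2}. From $\jp v\le\jp u+|u-v|$ and~\eqref{elem} we obtain
$$
\jp v\,I[g]\le\|g\|_1+I[\jp\cdot g]\le\|g\|_1+C\,|g|_w^{1/3}\|\jp\cdot g\|_1^{2/3}\le C\,|g|_w^{2/3}\|g\|_1^{1/3}\,.
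$$
Together with~\eqref{G3} this proves~\eqref{G2}. Finally, \eqref{bil} follows from~\eqref{split} and~\eqref{G2}.
\end{proof}

From now on we put $\gamma:=(1+\gamma_0)/2$ and $\gamma_1:=(1+\gamma)/2$.

\begin{lem}\label{L:K}
For $f\in\cF_L$ and $|g|_w<\infty$ we have
\begin{equation}\label{K1}
|K_fg|\le2Q^+(f,|g|)+f\,\nu[|g|]\le\big(\gamma|g|_w+C\|g\|_1\big)\,\nu[f]\,w\,.
\end{equation}
Moreover, for every $\eta>0$ there are $C_\eta$ and a mesh size $h_\eta$, independent of $f$ and $g$, such that
\begin{align}
\|K_fg\|_\infty&\le\eta\,|g|_w+C_\eta\|g\|_1\,,\label{K2}\\
\|K_fg\|_1&\le\eta\,|g|_w+C_\eta\sum_{V\in\cV_{h_\eta}}\Big|\int_Vg\,\rd v\Big|\,.\label{K3}
\end{align}
\end{lem}

\begin{proof}
{\bf (i)} Let $k:=2Q^+(f,|g|)+f\nu[|g|]$ and $p:=|g|_w^{2/3}\|g\|_1^{1/3}$. Young's inequality gives $p\le\eta|g|_w+C_\eta\|g\|_1$. The integrals of $f$ over planes are bounded by~\eqref{elem}, hence $Q^+(f,|g|)=Q^+(|g|,f)\le C\,I[g]$. Thus $k\le Cp$ by~\eqref{G2}, which proves~\eqref{K2}. On the other hand, \eqref{split}, \eqref{G1}, and~\eqref{G2} imply
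$$
k\le\Big(\big(\gamma_0+C\jp v^{-1/3}\big)|g|_w+Cp\Big)\,\nu[f]\,w\,.
$$
This yields~\eqref{K1} outside a sufficiently large ball. Inside the ball, $\nu[f]w$ is bounded from below, and we use $k\le Cp$.

{\bf (ii)} Let $g_h$ be obtained by averaging $g$ over each $h$-cube, and put $\varphi:=g-g_h$. Then $|\varphi|_w\le C|g|_w$. Poincar\'e's inequality on the cubes gives
$$
\int\varphi\,\psi\,\rd v=\int g\,(\psi-\psi_h)\,\rd v\le Ch\,\|g\|_2\,\|\nabla\psi\|_2
$$
for test functions $\psi$, that is, $\|\varphi\|_{\dot H^{-1}}\le Ch|g|_w$. By the Fourier slice theorem, the Radon transform $\mathcal R\varphi(\sigma,s):=\int_{z\cdot\sigma=s}\varphi\,\rd S$ satisfies $\|\mathcal R\varphi\|_{L_2(\mathbb S^2\times\R)}=c\,\|\varphi\|_{\dot H^{-1}}$. For fixed $u$, polar coordinates $v=u+s\sigma$ yield
$$
\int_{\R^3}\frac1{|u-v|^2}\Big|\int_{E(v,u)}\varphi\,\rd S\Big|^2\rd v=\int_{\mathbb S^2}\int_0^\infty|\mathcal R\varphi(\sigma,u\cdot\sigma+s)|^2\,\rd s\,\rd\sigma\le Ch^2|g|_w^2\,.
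$$
Hence $\|Q^+(f,\varphi)\|_2\le Ch|g|_w$ by~\eqref{Carl} and Minkowski's inequality. Since $\varphi$ has mean zero on each cube and $u\mapsto|u-v|$ is $1$-Lipschitz, we also have $|\nu[\varphi]|\le Ch|g|_w$. Using these bounds for $|v|\le R$ and~\eqref{bil} for $|v|>R$, we get
$$
\|K_f\varphi\|_1\le C\big(R^{3/2}h+R^{4-q}\big)|g|_w\,,\qquad R\ge1\,.
$$
Finally, $\int Q^+(f,g)\,\rd v=\int\nu[f]g\,\rd v$ implies
$$
\|K_fg_h\|_1\le C\|\jp\cdot g_h\|_1\le Ch^{q-4}|g|_w+\frac Ch\sum_{V\in\cV_h}\Big|\int_Vg\,\rd v\Big|\,.
$$
Taking first $R$ large and then $h$ small proves~\eqref{K3}.
\end{proof}

\subsection{Control by Finitely Many Averages}

Given $a$, $h$, and a function $g$ on $(0,T)\times\Om\times\R^3$, extended by zero, let $\Lambda_Tg$ be the vector with components
$$
\int_W\int_Ve^{at}g(t,x,v)\,\rd v\,\rd(t,x)\,,
$$
where $W$ runs through the $h$-cubes meeting $(0,T)\times\Om$ and $V\in\cV_h$. Again, $|\Lambda_Tg|$ is the maximum norm. The following estimate is the core of the paper.

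\begin{thm}\label{T:lin}
Suppose~\eqref{A}. There are $a,h,C_0>0$, depending only on $q$, $r$, $M$, and $L$, such that for every $T>0$ each solution $g$ to~\eqref{LP} satisfies
\begin{equation}\label{main}
\sup_{0\le t\le T}e^{at}\|g(t)\|\le C_0\big(\|g(0)\|+[e^{at}H]+|\Lambda_Tg|\big)\,.
\end{equation}
\end{thm}

\begin{proof}
Let $a:=(1-\gamma)/(2L)$ and $\beta:=\nu-a$. Then
\begin{equation}\label{beta}
\beta\ge\frac\nu2\ge\frac{\jp v}{2L}\,,\qquad \gamma\nu\le\gamma_1\beta\,.
\end{equation}
The function $f:=e^{at}g$ solves
$$
\partial_tf+v\cdot\nabla_xf+\beta f=Kf+e^{at}H\,,\qquad f=\cB f\ \text{ on }\Sigma_-\,.
$$
We set $N:=\sup_{t\le T}\|f(t)\|$ and $D:=\|g(0)\|+[e^{at}H]$. For $x\in\Om$ respectively $x\in\partial\Om$ we define
$$
m(t,x):=\int_{\R^3}|f(t,x,v)|\,\rd v\,,\qquad J(t,x):=\int_{v\cdot n>0}|f(t,x,v)|\,v\cdot n\,\rd v\,.
$$
By~\eqref{A2} and~\eqref{bil},
\begin{equation}\label{crude}
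\begin{gathered}
m\le CN\,,\qquad J\le CN\,,\qquad |Kf|\le CN\,,\qquad|\cB f|\le MJw\,,\\
|\partial_tf+v\cdot\nabla_xf|\le C(N+D)\jp vw\,.
\end{gathered}
\end{equation}
All functions are extended by zero. For a function $\phi$ on $\R\times\R^3$, let $\|\phi\|_*$ be the supremum of $\int_U|\phi|$ over all translates $U$ of the unit cube. We define $\|J\|_*$ in the same way with the measure $\rd t\,\rd S$ on $\R\times\partial\Om$. In five steps we bound $N$ by successively weaker quantities.

\smallskip
{\bf (i)} \emph{Large velocities.} We insert~\eqref{K1} into the integral equation~\eqref{mild} and use~\eqref{beta} and~\eqref{one}. This gives
$$
|f|\le\big(CD+M\|J\|_\infty+\gamma_1N+C\|m\|_\infty\big)\,w\,.
$$
Since $\gamma_1<1$, it follows that
\begin{equation}\label{s1}
N\le C\big(D+\|m\|_\infty+\|J\|_\infty\big)\,.
\end{equation}

{\bf (ii)} \emph{From suprema to local integrals.} Let $R\ge1$ and $\delta\in(0,1)$, and let $t_b$ and $x_b$ be the backward exit time and exit point of $(x,v)$. The damping factor in~\eqref{mild} is at most $e^{-s/(2L)}$. By~\eqref{crude}, the integral of $Kf$ over $s\notin[\delta,1/\delta]$ therefore contributes at most $C\delta N$, and so does the boundary term if $t_b\ge1/\delta$. For the remaining $s$ we use~\eqref{K2} with $\eta=\delta$. Hence
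\begin{equation}\label{point}
\begin{split}
|f(t,x,v)|\le CDw+C\delta N&+C_\delta\int_\delta^{1/\delta}m(t-s,x-sv)\,\rd s\\
&+M\,\mathbf 1_{\{t_b<1/\delta\}}\,J(t-t_b,x_b)\,w
\end{split}
\end{equation}
a.e. in $(0,T)\times\Om\times\R^3$ and a.e. on $(0,T)\times\Sigma_+$. The substitution $y=x-sv$ shows that
$$
\int_{|v|\le R}\int_\delta^{1/\delta}m(t-s,x-sv)\,\rd s\,\rd v\le C_{\delta,R}\|m\|_*\,.
$$
The velocities $|v|>R$ contribute at most $CN/R$ to $m$ and to $J$. Integrating~\eqref{point} over $|v|\le R$ we thus obtain
\begin{equation}\label{s2m}
\|m\|_\infty\le CD+C\big(R^{-1}+\delta R^3\big)N+C_{\delta,R}\|m\|_*+C\|J\|_\infty\,.
\end{equation}
For $x\in\partial\Om$ we multiply~\eqref{point} by $v\cdot n(x)$ before integrating, and we treat its last term more carefully. If $|v|\le R$ and $t_b\le\delta$, then $v\cdot n(x)\le\delta R^2/(2r)$ by~\eqref{tb}. These velocities contribute at most $C\delta R^2N$. On the set where $|v|\le R$ and $\delta<t_b<1/\delta$, the map $v\mapsto(t_b,x_b)$ is injective. Its inverse is a restriction of
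$$
(0,\infty)\times\partial\Om\ni(s,y)\mapsto\frac{x-y}s\,,
$$
whose Jacobian $s^{-4}|(x-y)\cdot n(y)|$ is at most $R\delta^{-3}$ there. Since $|x-x_b|\le R/\delta$, these velocities contribute at most $C_{\delta,R}\|J\|_*$. Consequently,
\begin{equation}\label{s2J}
\|J\|_\infty\le CD+C\big(R^{-1}+\delta R^4\big)N+C_{\delta,R}\big(\|m\|_*+\|J\|_*\big)\,.
\end{equation}
We insert~\eqref{s2m} and~\eqref{s2J} into~\eqref{s1} and choose first $R$ large and then $\delta$ small. The result is
\begin{equation}\label{s2}
N\le C\big(D+\|m\|_*+\|J\|_*\big)\,.
\end{equation}

{\bf (iii)} \emph{The boundary flux.} Let again $R\ge1$ and $\delta\in(0,1)$ be arbitrary. By~\eqref{tb} and~\eqref{layer}, the points of $(0,T)\times\Sigma_+$ with $|v|>R$, $t\le\delta$, or $t_b\le\delta$ contribute at most $C(R^{-1}+\delta R^2)N$ to $\|J\|_*$. At the other points, \eqref{crude} gives
$$
|f(t,x,v)|\le\frac1\delta\int_0^\delta|f(t-s,x-sv,v)|\,\rd s+C\delta(N+D)\jp vw\,.
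$$
For fixed $v$, the map $(s,x)\mapsto x-sv$ is injective on $\{0<s<t_b(x,v)\}$ and has Jacobian $v\cdot n(x)$. Integration against $v\cdot n\,\rd v\,\rd S\,\rd t$ therefore yields
$$
\|J\|_*\le C\big(R^{-1}+\delta R^2\big)(N+D)+C_{\delta,R}\|m\|_*\,.
$$
For suitable $R$ and $\delta$, estimate~\eqref{s2} improves to
\begin{equation}\label{s3}
N\le C\big(D+\|m\|_*\big)\,.
\end{equation}

{\bf (iv)} \emph{Reduction to velocity averages.} Given $(t_0,x_0)\in\R\times\R^3$, put
$$
\psi(t,x):=\exp\Big(-\frac{|t-t_0|+|x-x_0|}{8L}\Big)\,.
$$
Then $|\partial_t\psi+v\cdot\nabla_x\psi|\le\beta\psi/2$ by~\eqref{beta}. We apply Green's formula to $|f|\psi$. The incoming flux of $|f|$ does not exceed the outgoing one because of~\eqref{A3}, hence
$$
\frac12\iiint\beta\psi|f|\le\iint\psi(0)|f(0)|+\iiint\psi\,\big(|Kf|+e^{at}|H|\big)\,.
$$
With $k(t,x):=\|Kf(t,x,\cdot)\|_1$, the right-hand side is at most $C(D+\|k\|_*)$. As $(t_0,x_0)$ is arbitrary, we deduce $\|m\|_*\le C(D+\|k\|_*)$. We now estimate $k$ by~\eqref{K3}, with $\eta$ so small that the term $\eta N$ can be absorbed in~\eqref{s3}. With $h_0:=h_\eta$ we arrive at
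\begin{equation}\label{s4}
N\le C\Big(D+\max_{V\in\cV_{h_0}}\|\rho_V\|_*\Big)\,,\qquad \rho_V(t,x):=\int_Vf(t,x,v)\,\rd v\,.
\end{equation}

{\bf (v)} \emph{Regularity of the averages.} Fix $V\in\cV_{h_0}$ and put $R:=2/h_0$, so that $|v|\le R$ on $V$. For $0<\tau\le1/R$ define
$$
\rho^\tau(t,x):=\int_V\frac1\tau\int_0^\tau f(t-s,x-sv,v)\,\rd s\,\rd v\,.
$$
Suppose that $t\notin[0,\tau]\cup[T,T+\tau]$ and $\dist(x,\partial\Om)>R\tau$. Then each segment occurring in this integral lies entirely inside or entirely outside of $(0,T)\times\Om$, and~\eqref{crude} gives $|\rho_V-\rho^\tau|\le C\tau(N+D)$. By~\eqref{layer}, the other points have measure at most $C\tau$ in every unit cube. Therefore,
\begin{equation}\label{s5a}
\|\rho_V-\rho^\tau\|_*\le C\tau(N+D)\,.
\end{equation}
Let $U$ be a unit cube and $z\in[-1,1]^4$. The values of $\rho^\tau$ on $U\cup(U+z)$ do not change if $f$ is cut off outside the cube of side length $5$ concentric with $U$. After doing so, $f$ has norm at most $CN$ in $L_2(\R^4\times V)$. We take the Fourier transform in $(t,x)$, with dual variable $\zeta=(\varpi,\xi)$. The Cauchy--Schwarz inequality gives
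$$
|\widehat{\rho^\tau}(\zeta)|^2\le\|\hat f(\zeta,\cdot)\|_{L_2(V)}^2\int_V\min\Big\{1,\frac4{\tau^2|\varpi+v\cdot\xi|^2}\Big\}\,\rd v\le\frac C{\tau|\zeta|}\,\|\hat f(\zeta,\cdot)\|_{L_2(V)}^2\,.
$$
For the last step one integrates first in the direction of $\xi$ if $|\varpi|\le2R|\xi|$. Otherwise one uses $|\varpi+v\cdot\xi|\ge|\varpi|/2$ and $\min\{1,y^2\}\le|y|$. Since $|e^{iz\cdot\zeta}-1|^2\le2|z||\zeta|$, Plancherel's theorem yields
\begin{equation}\label{s5b}
\|\rho^\tau(\cdot+z)-\rho^\tau\|_*\le CN\,(|z|/\tau)^{1/2}\,.
\end{equation}
Now let $h\le h_0$. At a point $p$ of an $h$-cube $W$ we have
$$
|\rho_V(p)|\le h^{-4}\int_{[-h,h]^4}|\rho_V(p+z)-\rho_V(p)|\,\rd z+h^{-4}\Big|\int_W\rho_V\Big|\,,
$$
and $\int_W\rho_V$ is either zero or a sum of $(h_0/h)^3$ components of $\Lambda_Tg$. Thus \eqref{s5a} and~\eqref{s5b} imply
$$
\|\rho_V\|_*\le C\big(\tau+(h/\tau)^{1/2}\big)(N+D)+C_h\,|\Lambda_Tg|\,.
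$$
We insert this into~\eqref{s4} and choose first $\tau$ and then $h$ small. This proves~\eqref{main}.
\end{proof}

From now on $a$, $h$, and $C_0$ are those of Theorem~\ref{T:lin}. The covering argument in part {\bf (c)} of the next result is a variant of that of Ladyzhenskaya \cite{Lad}, see also \cite{CL}.

\begin{cor}\label{C:lin}
Suppose~\eqref{A} and let $T>0$.
\begin{itemize}
\item[\bf (a)] Each solution to~\eqref{LP} satisfies $\|g(t)\|\le Ce^{Ct}\big(\|g(0)\|+[H]\big)$ for $0\le t\le T$.
\item[\bf (b)] If $H=0$, then
$$
\|g(T)\|\le C_0e^{-aT}\|g(0)\|+C_0\int_0^Te^{-a(T-t)}|\sP_hg(t)|\,\rd t\,.
$$
\item[\bf (c)] Let $\mathcal G$ be a family of functions such that the difference of any two of them solves~\eqref{LP} with $H=0$, the coefficient being allowed to depend on the pair. Suppose that their initial values form a set of diameter at most $d$ in $Z$. Then $\mathcal G$ splits into at most $\exp(C_T|\Om|)$ subfamilies, for each of which the values at time $T$ form a set of diameter at most $2C_0e^{-aT}d$.
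\end{itemize}
\end{cor}

\begin{proof}
Clearly,
$$
|\Lambda_Tg|\le\int_0^Te^{at}|\sP_hg(t)|\,\rd t\le\int_0^Te^{at}\|g(t)\|\,\rd t\,.
$$
Hence~\eqref{main} gives {\bf (b)} and, being valid on every subinterval $[0,t]$, also {\bf (a)} by Gronwall's inequality. In the situation of {\bf (c)}, part {\bf (a)} shows that the vectors $\Lambda_Tg$, $g\in\mathcal G$, lie in a cube of side length $C_T'd$. By~\eqref{count}, they have $\ell\le C(1+T)|\Om|$ components. We divide this cube into at most $(1+C_T')^\ell$ cubes of side length at most $d$ and split $\mathcal G$ accordingly. The claim follows by applying~\eqref{main} to differences within a subfamily.
\end{proof}

For the stability analysis we also need existence and a comparison principle.

\begin{lem}\label{L:exist}
Suppose~\eqref{A}.
\begin{itemize}
\item[\bf (a)] For $g_0\in Z$ and $[H]<\infty$, problem~\eqref{LP} has a unique solution with $g(0)=g_0$.
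\item[\bf (b)] Let $g\ge0$ belong to the class~\eqref{class}, with $g(0)=0$, $g\le\cB g$ on $\Sigma_-$, and
$$
\partial_tg+v\cdot\nabla_xg+\nu g\le\big(\gamma_1|g|_w+C\|g\|_1\big)\nu w\,.
$$
Then $g=0$.
\end{itemize}
\end{lem}

\begin{proof}
Uniqueness follows from Corollary~\ref{C:lin}~{\bf (a)}. Let $\lambda>0$ and regard $f=e^{-\lambda t}g$ as a function on $(0,T)\times\big((\Om\times\R^3)\cup\Sigma_+\big)$. Problem~\eqref{LP} is equivalent to $f=f^0+\mathcal Tf$. Here $f^0$ depends only on $g_0$ and $H$ and is bounded by a multiple of $w$, while $\mathcal Tf$ is given by~\eqref{mild} with $\beta=\nu+\lambda$, zero initial value, incoming value $\cB f$, and source $Kf$.

Let $N$, $\bar m$, and $\bar J$ be the essential suprema of $|f|/w$ and of the functions $m$ and $J$ associated with $f$ as above. Let $N'$, $\bar m'$, and $\bar J'$ be those for $\mathcal Tf$. Then
\begin{equation}\label{tri}
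N'\le\gamma_1N+C\bar m+C\bar J\,,\qquad \bar m'\le C\bar J+\eta_\lambda N\,,\qquad \bar J'\le\eta_\lambda N\,,
\end{equation}
where $\eta_\lambda\to0$ as $\lambda\to\infty$. Indeed, the first inequality follows from~\eqref{K1} and~\eqref{one}. For the other two, the source term in $\mathcal Tf$ is at most $C\lambda^{-1}N\jp vw$, and the boundary term is at most $Me^{-\lambda t_b}\bar Jw$. Moreover, $\int_{v\cdot n>0}e^{-\lambda t_b}w\,v\cdot n\,\rd v\to0$ uniformly on $\partial\Om$ by~\eqref{tb} and dominated convergence.

If first $A$ and then $\lambda$ is large, \eqref{tri} shows that $\mathcal T$ is a strict contraction for the equivalent norm $N+A\bar m+A^2\bar J$. This proves {\bf (a)}. Under the assumptions of {\bf (b)}, the same estimates give~\eqref{tri} with $(N',\bar m',\bar J')=(N,\bar m,\bar J)$, so that $f=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Nonlinear Problem: Proofs of Theorems~\ref{MainT} and~\ref{T:stab}}\label{Sec4}
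%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let now $L=L(q,M)$ be the constant of Proposition~\ref{P:bounds}. If $F_1$ and $F_2$ are solutions to~\eqref{BE} with values in the convex set $\cF_L$, then $g=F_1-F_2$ solves~\eqref{LP} with $H=0$ and coefficient $F=(F_1+F_2)/2$, because
$$
Q(F_1,F_1)-Q(F_2,F_2)=Q(F,g)+Q(g,F)\,.
$$

\subsection*{Proof of Theorem~\ref{MainT}}

Part {\bf (b)} follows from this observation, Proposition~\ref{P:bounds}, Corollary~\ref{C:lin}~{\bf (b)}, and~\eqref{count}.

As for {\bf (a)}, let $\cX$ be the set of initial values of those global admissible solutions that take values in $\cF_L$ for all times. By Proposition~\ref{P:bounds}, $\cX$ is nonempty and contains $F(t)$, $t\ge t_B$, for every global admissible solution with $\|F(0)\|\le B$. By Corollary~\ref{C:lin}~{\bf (a)}, these solutions define a semigroup of Lipschitz maps $\Phi(t):\cX\to\cX$.

The set $\cX$ is closed in $Z$. Indeed, if initial values in $\cX$ converge, then the solutions and their traces converge in the weighted supremum norm on bounded time intervals. The limit solves~\eqref{BE} by~\eqref{bil}, and it inherits all bounds.

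Fix $T$ with $2C_0e^{-aT}\le1/2$ and let $\cX_j$ be the closure of $\Phi(jT)\cX$. These sets decrease, and $\cX$ has diameter at most $L$. Applying Corollary~\ref{C:lin}~{\bf (c)} $j$ times, we obtain
\begin{equation}\label{entropy}
\mathcal N\big(\cX_j,2^{-j}L\big)\le\exp\big(j\,C_T|\Om|\big)\,,\qquad j\ge0\,.
\end{equation}
Hence every sequence $(y_j)$ with $y_j\in\cX_j$ is totally bounded, and its cluster points belong to $\cA':=\bigcap_j\cX_j$. It follows that $\cA'$ is nonempty and compact and that $\sup_{y\in\cX_j}\dist_Z(y,\cA')\to0$. Since $\Phi(t)\cX\subset\cX_j$ for $t\ge jT$, the set $\cA'$ has the claimed attraction property. The bound on its covering numbers follows from~\eqref{entropy}.

It remains to show $\cA=\cA'$. A bounded admissible solution on $\R$ lies in $\cX$ at all times by Proposition~\ref{P:bounds}, so $\cA\subset\cA'$. Conversely, each $y\in\cA'$ is the limit of a sequence $\Phi(T)y_j$ with $y_j\in\cX_j$. Passing to a subsequence, we find $y'\in\cA'$ with $y=\Phi(T)y'$. Repeating this step yields a bounded admissible solution on $\R$ through $y$.\qed

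\subsection*{Proof of Theorem~\ref{T:stab}~(a): The Spectrum}

By Proposition~\ref{P:bounds}, $F_*$ takes values in $\cF_L$. Lemma~\ref{L:exist} and Corollary~\ref{C:lin} show that~\eqref{LP} with $F=F_*$ and $H=0$ defines a locally bounded semigroup $(\T(t))_{t\ge0}$ on $Z$. It leaves $Z_0$ invariant by Green's formula, since $\int Q(f,g)\,\rd v=0$. We consider it on the complexification of $Z_0$. Its orbits are continuous in $L_1$, though in general not in $Z$.

Let $\alpha(t)$ be the infimum of all $d$ such that the image of the unit ball under $\T(t)$ has a finite cover by sets of diameter at most $d$. Corollary~\ref{C:lin}~{\bf (c)}, applied to real and imaginary parts, gives $\alpha(t)\le Ce^{-at}$. Nussbaum's theorem \cite{Nussbaum} states that each spectral value of $\T(1)$ of modulus greater than $\lim_j\alpha(j)^{1/j}$ is an isolated eigenvalue of finite algebraic multiplicity. Hence the spectral subspace $E$ of $\T(1)$ corresponding to $\{|z|\ge e^{-a/2}\}$ has finite dimension $\ell$.

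The space $E$ is invariant under each $\T(t)$. As all norms on $E$ are equivalent, $\T(t)|_E$ is continuous in $t$ and thus equals $e^{t\mathbb A}$ for a linear map $\mathbb A$ on $E$. By uniqueness, $\varphi$ solves~\eqref{EV} if and only if $\T(t)\varphi=e^{\lambda t}\varphi$ for all $t\ge0$. The eigenvalues with $\mathrm{Re}\,\lambda\ge-a/2$ are therefore exactly those of $\mathbb A$, and by their multiplicities we mean the algebraic multiplicities for $\mathbb A$.

The real functions in $E$ form a real vector space of dimension $\ell$, on which $|\det\T(T)|\ge e^{-aT\ell/2}$. By Corollary~\ref{C:lin}~{\bf (c)}, the image of its unit ball under $\T(T)$ is covered by $\exp(C_T|\Om|)$ of its balls of radius $4C_0e^{-aT}$. Comparing volumes, we get
$$
e^{-aT\ell/2}\le\exp(C_T|\Om|)\,\big(4C_0e^{-aT}\big)^\ell\,.
$$
If $T$ is fixed with $4C_0e^{-aT/2}\le e^{-1}$, this yields $\ell\le C_T|\Om|$.\qed

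\subsection*{Preparation of the Proofs of Stability and Instability}

In the rest of this section, constants may also depend on $F_*$ and $\Om$.

\begin{lem}\label{L:local}
There is $\delta_1>0$ with the following property. If $g_0\in Z_0$, $\|g_0\|\le\delta_1$, and $F_*+g_0\ge0$, then~\eqref{BE} has a unique nonnegative solution $F=F_*+g$ on $[0,1]$ with $g(0)=g_0$. Moreover, $g(t)\in Z_0$ and
$$
\|g(t)\|\le C\|g_0\|\,,\qquad\|g(t)-\T(t)g_0\|\le C\|g_0\|^2\,,\qquad 0\le t\le1\,.
$$
\end{lem}

\begin{proof}
We have to solve~\eqref{LP} with coefficient $F_*$ and $H=Q(g,g)$. By Lemma~\ref{L:exist}~{\bf (a)}, Corollary~\ref{C:lin}~{\bf (a)}, and~\eqref{bil}, the contraction principle provides a solution obeying both estimates. Green's formula gives $g(t)\in Z_0$.

Let $F^\pm:=\max\{\pm F,0\}$. Then $Q^+(F,F)\ge-2Q^+(F^+,F^-)$ and $F^+\le F_*+|g|$. The chain rule, \eqref{K1}, and~\eqref{bil} yield
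\begin{align*}
\partial_tF^-+v\cdot\nabla_xF^-+\nu[F_*]F^-&\le2Q^+(F_*+|g|,F^-)+\nu[|g|]F^-\\
&\le\big((\gamma+C\delta_1)|F^-|_w+C\|F^-\|_1\big)\,\nu[F_*]\,w\,.
\end{align*}
Moreover, $F^-\le\cB F^-$ on $\Sigma_-$. Hence $F^-=0$ by Lemma~\ref{L:exist}~{\bf (b)} if $\delta_1$ is small. For small $\delta_1$ we also have $\nu[F]\ge\nu[F_*]/2$. If $\tilde F$ is another nonnegative solution with the same initial value, then $(F+\tilde F)/2$ therefore takes values in $\cF_{L'}$ for some $L'$, and Corollary~\ref{C:lin}~{\bf (a)} gives $\tilde F=F$.
\end{proof}

With this lemma at hand we may argue as for smooth maps in a Banach space \cite[Section~5.1]{Henry}, taking care only that the initial values are nonnegative.

\subsection*{Proof of Theorem~\ref{T:stab}~(b): Stability}

By the proof of part {\bf (a)}, the spectral radius of $\T(1)$ is less than one. Hence $\T(1)$ has norm $\kappa<1$ for some equivalent norm on $Z_0$. By Lemma~\ref{L:local}, a solution starting close enough to $F_*$ extends over successive unit intervals, and on each of them its distance to $F_*$ in this norm shrinks at least by the factor $(1+\kappa)/2$. The first estimate of Lemma~\ref{L:local} covers the intermediate times.\qed

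\subsection*{Proof of Theorem~\ref{T:stab}~(c): Instability}

Now the spectral radius $\varrho$ of $\T(1)$ exceeds one. For each of the finitely many eigenvalues $z$ of $\T(1)$ with $|z|=\varrho$, let $P_z$ be the spectral projection. Let $p\ge0$ be the largest integer such that one of the operators $Y_z:=(\T(1)-z)^pP_z$ is nonzero. With $b_j:=(1+j)^p\varrho^j$ we have
\begin{equation}\label{jordan}
\T(j)=\binom jp\sum_{|z|=\varrho}z^{j-p}\,Y_z+o(b_j)\quad\text{as } j\to\infty\,,\qquad \|\T(j)\|\le Cb_j\,.
\end{equation}

The functions $\varphi\in Z_0$ with $\varphi\ge-cF_*$ for some $c\ge0$ span $Z_0$. Indeed, any $\phi\in Z_0$ equals $(\phi^+-cF_*)-(\phi^--cF_*)$, where we take $c=\iint\phi^+/\iint F_*$ for an impermeable wall and $c=0$ otherwise. We may thus fix such a $\varphi$ for which not all $Y_z\varphi$ vanish. The nonzero ones are linearly independent, and so~\eqref{jordan} provides $c_1>0$ with
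\begin{equation}\label{lower}
\|\T(j)\varphi\|_{L_1}\ge c_1b_j\qquad\text{for all large }j\,.
\end{equation}

For small $\delta>0$ we have $F_*+\delta\varphi\ge0$. Let $F_*+g$ be the solution with this initial value. As long as Lemma~\ref{L:local} applies,
$$
g(j)=\delta\,\T(j)\varphi+\sum_{i<j}\T(j-1-i)R_i\,,\qquad R_i\in Z_0\,,\quad\|R_i\|\le C\|g(i)\|^2\,.
$$
Since $b_i\le\varrho^{i-j}b_j$ for $i\le j$, we have
$$
\sum_{i<j}b_{j-1-i}\,b_i^2\le b_j^2\sum_{l\ge1}b_{l-1}\varrho^{-2l}\le Cb_j^2\,.
$$
By induction there are thus $C_1,\eta_1>0$, independent of $\delta$, such that the solution exists on $[0,j]$ and satisfies
$$
\|g(j)-\delta\,\T(j)\varphi\|\le C_1(\delta b_j)^2\qquad\text{whenever }\delta b_j\le\eta_1\,.
$$
Let $\eta\le\eta_1$, and let $j$ be maximal with $\delta b_j\le\eta$. Then $\delta b_j\ge\eta/(2^p\varrho)$, and $j\to\infty$ as $\delta\to0$. If $\eta$ is fixed small enough, \eqref{lower} gives
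$$
\|g(j)\|_{L_1}\ge(c_1-C\eta)\,\delta b_j\ge\frac{c_1\eta}{2^{p+1}\varrho}=:\ve_0
$$
for all small $\delta$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{Sec5}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection*{Moving and Unevenly Heated Walls}

We prove Proposition~\ref{P:intro}. A bounded domain of class $C^2$ satisfies~\eqref{A1} for some $r\in(0,1]$. The kernel~\eqref{diffuse} satisfies~\eqref{A3} with equality because $U\cdot n=0$, and it satisfies~\eqref{A2} after $M$ has been enlarged.

If $F$ solves~\eqref{BE} with Knudsen number $\ve\le1$, then $F(\ve t,\ve x,v)$ solves it with Knudsen number one in $\ve^{-1}\Om$. This rescaling preserves the norm of $Z$, the bounds~\eqref{HB}, and the assumptions~\eqref{A} with the same $r$ and $M$. Since $|\ve^{-1}\Om|=\ve^{-3}|\Om|$, Proposition~\ref{P:intro} follows from Theorem~\ref{MainT} (if no global admissible solution exists, there is nothing to prove).\qed

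\smallskip
In the original variables the cells have spatial side length $h\ve$, and the rate in~\eqref{det} is $a/\ve$. Thus all detail below a fixed fraction of the mean free path is determined by the cell averages, up to an error that decays on the scale of the mean free time. Moreover, Theorem~\ref{T:stab} shows that an admissible steady state has at most $C\ve^{-3}$ unstable eigenvalues.

\subsection*{Open Vessels}

The choice $\mu=0$ gives the inflow problem. Its special case with a local Maxwellian $G$ is the complete condensation condition for a vapor in contact with its condensed phase \cite{Sone}. Since $G$ and $\mu$ only need to be measurable in $x$, one may also impose inflow on a part of $\partial\Om$ and~\eqref{diffuse} on the rest, as for a channel between reservoirs at different pressures. The rescaling above applies without change. Specular reflection is not covered by~\eqref{A2}.

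\subsection*{On the Dependence on the Volume}

Let $\Om$ be the union of $\ell$ unit balls whose centers have mutual distances at least $5$, and assume~\eqref{diffuse} with $\Theta=1$ and $U=0$. Any function that equals $c_ie^{-|v|^2/2}$ on the $i$-th ball, with $c_i\in[1,2]$, is an admissible steady state for some $M$ independent of $\ell$. Hence $\dim\cA\ge\ell=3|\Om|/(4\pi)$, and the linear growth in $|\Om|$ cannot be improved under the assumptions of Theorem~\ref{MainT}. We do not know whether the order $\ve^{-3}$ is attained in a fixed connected domain.

\begin{appendix}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition~\ref{P:bounds}}\label{AppA}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this appendix, constants depend only on $q$ and $M$ unless stated otherwise. From Section~\ref{Sec3} we use only \eqref{Carl}, \eqref{split}, and~\eqref{G1}. We start with the collision operator.

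\begin{lem}\label{L:A}
There are $\nu_0,L_0>0$ such that each bounded function $f=f(v)$ obeying~\eqref{HB} satisfies
\begin{equation}\label{a1}
\nu[f]\ge\nu_0\jp v\,,\qquad Q^+(f,f)\le\Big(\frac14\|f\|_\infty+L_0\Big)\nu[f]\,.
\end{equation}
Moreover, for each $b>0$ there is $c_b$ such that $\|f\|_\infty\le b$ implies
\begin{equation}\label{a2}
Q^+(f,f)\le\big(\gamma|f|_w+c_b\big)\,\nu[f]\,w\,.
\end{equation}
\end{lem}

\begin{proof}
For $s>0$ let $f_s:=f\,\mathbf 1_{\{f>s\}}$, so that $f\le s+f_s$ and $\|f_s\|_1\le M/\log(1+s)$. Taking first $s$ large and then $\delta$ small, we see that $f$ has mass at most $1/(2M)$ in each ball of radius $\delta$. Thus $\nu[f]\ge\delta/(2M)$. Since also $\nu[f]\ge|v|/M-M$, the first inequality follows.

By symmetry, $Q^+(f,f)$ is at most twice the part of~\eqref{Carl} where $|u-v|\le|z-v|$. For fixed $z$ and $\theta>0$, the set $\{u\,;\,|u-v|\le\theta|z-v|\}$ has measure $\pi\theta^2|z-v|$ with respect to $\delta_0((u-v)\cdot(z-v))\,\rd u$. We use $f(u)\le s+f_s(u)$. The constant $s$ contributes at most $2s\,\nu[f]$. Where $|u-v|\le|z-v|/4$, we bound $f_s(u)$ by $\|f\|_\infty$ and integrate in $u$ first. Where $|z-v|<4|u-v|$, we bound $f(z)$ by $\|f\|_\infty$ and integrate in $z$ first. This gives
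$$
Q^+(f,f)\le2s\,\nu[f]+\frac18\|f\|_\infty\,\nu[f]+32\,\|f\|_\infty\,\nu[f_s]\,.
$$
By the Cauchy--Schwarz inequality, $\nu[f_s]\le C\jp v\,\|f_s\|_1^{1/2}$, which is at most $\nu[f]/256$ for large $s$. This proves~\eqref{a1}.

Finally, if $\|f\|_\infty\le b$, then~\eqref{split} and~\eqref{G1} give $Q^+(f,f)\le\gamma|f|_w\nu[f]w$ outside a ball whose radius depends only on $b$, $q$, and $M$. Inside this ball, \eqref{a2} follows from~\eqref{a1}.
\end{proof}

\subsection*{Proof of Proposition~\ref{P:bounds}}

Let $F$ be a global admissible solution with $\|F(0)\|\le B$, and write $\nu:=\nu[F]$.

{\bf (i)} We first bound the incoming values. Let $d$ be the distance to $\partial\Om$. Let $\phi=\phi(t,x)\ge0$ and $\chi=\chi(x,v)\in[0,1]$ be smooth with compact support, that of $\phi$ lying in $\{t>0\}$. Green's formula with the test function $\phi\chi\,(1-d/\delta)_+$ and~\eqref{HB} give
\begin{align*}
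\iiint_{x\in\partial\Om}F\phi\chi\,v\cdot n\,\rd v\,\rd S\,\rd t&=-\lim_{\delta\to0}\frac1\delta\iiint_{x\in\Om,\ d<\delta}F\phi\chi\,v\cdot\nabla d\,\rd v\,\rd x\,\rd t\\
&\le M\iint_{x\in\partial\Om}\phi\,\rd S\,\rd t\,.
\end{align*}
Letting $\chi$ tend to the indicator function of $\Sigma_+$ on $\partial\Om\times\R^3$, we see that the outgoing flux of $F$ is at most $M$ almost everywhere. Hence $F\le(M+M^2)w$ on $\Sigma_-$ by~\eqref{A2}.

{\bf (ii)} Let $p\in\{1,w\}$, and let $y(t)$ be the norm of $F(t)/p$ in $L_\infty(\Om\times\R^3)$. Suppose that, for some $\kappa\in(0,1)$, $c\ge M+M^2$, and $t_0\ge0$,
$$
Q^+(F,F)\le(\kappa y(t)+c)\,\nu\,p\,,\qquad t\ge t_0\,.
$$
We claim that then, with $c':=c/(1-\kappa)$ and $a':=(1-\kappa)\nu_0/2$,
\begin{equation}\label{a3}
y(t)\le c'+\frac2{1-\kappa}\,e^{-a'(t-t_0)}\,y(t_0)\,,\qquad t\ge t_0\,.
\end{equation}
We may assume $t_0=0$. Given $T>0$, let $N:=\sup_{t\le T}e^{a't}(y(t)-c')_+$ and $f:=e^{a't}(F-c'p)$. Then $f(0)\le y(0)p$, and $f\le0$ on $\Sigma_-$ by {\bf (i)}. Moreover,
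$$
\partial_tf+v\cdot\nabla_xf+(\nu-a')f\le\kappa N\nu\,p\le\frac{1+\kappa}2\,N\,(\nu-a')\,p\,.
$$
From~\eqref{mild} and~\eqref{one} we infer $N\le y(0)+(1+\kappa)N/2$, which proves~\eqref{a3}.

{\bf (iii)} By~\eqref{a1} we may apply~\eqref{a3} with $p=1$ and $\kappa=1/4$. Hence $F\le C(1+B)$ at all times, and $F\le C$ after a time $t_1$ depending on $B$. By~\eqref{a2} we may then apply~\eqref{a3} twice with $p=w$ and $\kappa=\gamma$. With $t_0=0$ and $b=C(1+B)$ it bounds $\|F(t_1)\|$ in terms of $B$. With $t_0=t_1$ and $b=C$ it gives $\|F(t)\|\le L$ for $t\ge t_B$, where $L$ does not depend on $B$. Enlarging $L$ so that $L\ge1/\nu_0$ completes the proof.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transport Equations in Bounded Domains}\label{AppB}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection*{Geometry}

For $(x,v)\in(\Om\times\R^3)\cup\Sigma_+$ with $v\neq0$ we set
$$
t_b(x,v):=\inf\{s>0\,;\,x-sv\notin\Om\}\,,\qquad x_b:=x-t_bv\,.
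$$
The interior ball in~\eqref{A1} shows that
\begin{equation}\label{tb}
t_b(x,v)\ge\frac{2r\,v\cdot n(x)}{|v|^2}\,,\qquad(x,v)\in\Sigma_+\,.
\end{equation}
Condition~\eqref{A1} also implies that, at a scale comparable to $r$, the boundary is locally the graph of a $1$-Lipschitz function. Hence, for every unit cube $X\subset\R^3$ and $0<\delta\le1$,
\begin{equation}\label{layer}
S(\partial\Om\cap X)\le C_r\,,\qquad\big|\{x\in X\,;\,\dist(x,\partial\Om)\le\delta\}\big|\le C_r\,\delta\,.
\end{equation}
Finally, each point of $\Om$ lies in a ball of radius $r$ contained in $\Om$. If an $h$-cube meets $\Om$, then the concentric cube of side length $5$ contains such a ball. Each point belongs to at most $(6/h)^3$ of these larger cubes, so that
\begin{equation}\label{count}
\#\{h\text{-cubes meeting }\Om\}\le C_r\,h^{-3}|\Om|\,.
\end{equation}

\subsection*{Traces and Characteristics}

For the following facts see \cite[Chapter~9]{CIP} and \cite{Mischler}. Consider measurable functions $f$ on $(0,T)\times\Om\times\R^3$ such that, for some $c>0$,
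\begin{equation}\label{class}
|f|\le c\,w\,,\qquad|\partial_tf+v\cdot\nabla_xf|\le c\,\jp v\,w\,.
\end{equation}
By~\eqref{bil}, all solutions in this paper belong to this class. Such a function is absolutely continuous along almost every characteristic and belongs to $C([0,T],L_1(\Om\times\R^3))$. Its values $f(t)$, $0\le t\le T$, and its traces on $(0,T)\times\Sigma_\pm$ inherit every bound of the form $|f|\le c\,w$. The chain rule holds for $|f|$ and $f^\pm$, and Green's formula holds with bounded Lipschitz test functions.

Suppose that $\partial_tf+v\cdot\nabla_xf+\beta f=H$ with $0\le\beta\le c\jp v$. Put $\tau:=\min\{t,t_b\}$ and
$$
e(s):=\exp\Big(-\int_0^s\beta(t-s',x-s'v,v)\,\rd s'\Big)\,.
$$
Then, a.e. in $(0,T)\times\Om\times\R^3$ and a.e. on $(0,T)\times\Sigma_+$,
\begin{equation}\label{mild}
f(t,x,v)=e(\tau)\,f(t-\tau,x-\tau v,v)+\int_0^\tau e(s)\,H(t-s,x-sv,v)\,\rd s\,,
\end{equation}
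where the first term involves the initial value or the incoming trace. Conversely, \eqref{mild} defines a solution with prescribed initial and incoming values. We repeatedly use that
\begin{equation}\label{one}
\int_0^\tau e(s)\,\beta(t-s,x-sv,v)\,\rd s=1-e(\tau)\le1\,.
\end{equation}

\end{appendix}

\end{document}
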